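# Uniform boundedness of orbits of rational maps in multiplicative groups of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi$ be a rational function of degree $d\ge2$ in characteristic zero, not of the form $\beta z^{\pm d}$. We prove that an orbit of $\varphi$ contains at most $C(d)^{r+1}$ elements of any multiplicative group of rank $r$. This proves the conjecture of Krieger, Levin, Scherr, Tucker, Yasufuku and Zieve on $S$-units in orbits, in a stronger form that involves neither the ground field nor a set of places.

## 1. Introduction

Call a rational function $\varphi$ of degree $d\ge 2$ *monomial* if $\varphi=\beta z^{\pm d}$. Write $\mathcal O_\varphi(\alpha)=\{\varphi^n(\alpha):n\ge0\}$.

**Conjecture** (Krieger–Levin–Scherr–Tucker–Yasufuku–Zieve [K+, Conjecture 1.2]). *There is a constant $C(s,d)$ with the following property. Let $K$ be a number field, $S$ a set of $s$ places containing the archimedean ones, $\varphi\in K(z)$ non-monomial of degree $d\geq 2$, and $\alpha\in\mathbb P^1(K)$. Then $\mathcal O_\varphi(\alpha)$ contains at most $C(s,d)$ $S$-units.*

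### Previous results

Finiteness for each $\varphi$ follows from Siegel's theorem. The following was known about uniformity.

- Levin's theorem on preimages [L, Theorem 2] gives the conjecture for maps $(z^d+\dots+a_1z)/(b_{d-1}z^{d-1}+\dots+1)$ with $S$-integral coefficients.
- In [K+] it is proved for monic polynomials with $S$-integral coefficients and some other special classes. The general case is deduced there from the Bombieri–Lang conjecture.
- Hsia and Silverman [HS] bound the number of integral points in an orbit. Their bound involves $\log^+(h(\varphi)/\hat h_\varphi(\alpha))$.
- Yap [Y1] obtained a uniform bound for polynomials with a bounded number of places of bad reduction. In [Y2] he bounded the number of small points of a rational map, again in terms of the number of bad places.

As far as I know, the conjecture was open for every $d$, even for $K=\mathbb Q$.

### New results

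The rank of an abelian group $\Gamma$ is $\dim_{\mathbb Q}(\Gamma\otimes\mathbb Q)$. We do not assume that $\Gamma$ is finitely generated.

**Theorem 1.** *For each $d\ge2$ there is a constant $C(d)$ with the following property. Let $K$ be any field of characteristic zero, $\varphi\in K(z)$ non-monomial of degree $d$, and $\Gamma\subset K^*$ a subgroup of rank at most $r$. Then for every $\alpha\in\mathbb P^1(K)$,*
$$|\mathcal O_\varphi(\alpha)\cap\Gamma|\le C(d)^{r+1}.$$

The group of $S$-units has rank $s-1$, so we obtain:

**Corollary 2.** *The conjecture holds, with $C(s,d)=C(d)^s$.*

Theorem 1 is stronger than the conjecture, because a group of rank one can involve arbitrarily many primes and fields of arbitrarily large degree. It is an analogue for orbits of the Evertse–Schlickewei–Schmidt theorem [ESS]. For $r=0$ it says that no orbit contains more than $C(d)$ roots of unity. We also prove:

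**Theorem 3.** *Under the same hypotheses, $\Gamma$ contains at most $C(d)^{r+1}$ preperiodic points of $\varphi$.*

The case $r=0$ of Theorem 3 also follows from the recent uniform bounds on common preperiodic points of DeMarco–Mavraki [DM] and Ji–Yap [JY]. We do not use those results.

Characteristic zero is necessary in Theorem 1: over $\mathbb F_p(t)$, the orbit of $t$ under $z^p+1$ consists of the elements $(t+n)^{p^n}$. We do not address Conjecture 1.1 of [K+], which concerns the whole image $\varphi(K)$.

### Method

Levin's idea in [L, §3] is to eliminate the coefficients of $\varphi$ by linear algebra. The points of an orbit then satisfy an equation over $\mathbb Z$ that is independent of $\varphi$, and this can be studied as an equation in a torus. His argument needs $2d$ consecutive points of the orbit to be units. We apply the elimination to monomials in points that may be arbitrarily far apart.

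Section 3 bounds the number of points of small canonical height, starting from Levin's determinant. Section 4 shows that the remaining visits to $\Gamma$ fall into boundedly many classes, in each of which the visiting times grow like a tower of exponentials. Section 5 carries out the elimination, which produces multiplicative relations with controlled exponents. In Section 6 these relations bound the height of $\varphi$ and its field of definition in terms of the first few visiting times. Baker's method then excludes the later visits.

The division into small and large points follows [BS] and [ESS]. The use of short multiplicative relations is in the spirit of [BMZ].

## 2. Preliminaries

Implied constants depend only on $d$ and on any subscripts shown.

### 2.1. Heights

In Sections 2 and 3, $K$ is either a number field or the function field of a curve over $\overline{\mathbb Q}$. In the function field case, rank means rank modulo $\overline{\mathbb Q}^*$.

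The height $h$ on $\overline K$ is the absolute logarithmic Weil height in the first case. In the second it is normalized by $h(f)=\deg f$ for $f\in K$. The symbol $\sum_v$ denotes the usual *weighted* sum over the places of a sufficiently large finite extension. Thus the product formula holds and $h(x)=\sum_v\log\|x\|_v$, where $\|\cdot\|_v$ is the maximum norm.

Put $\kappa_v=1$ for archimedean $v$ and $\kappa_v=0$ otherwise. Then $\kappa=\sum_v\kappa_v$ is $1$ for number fields and $0$ for function fields. For a rational map $\psi$, let $h(\psi)$ be the projective height of its coefficient vector, and put
$$H(\psi)=h(\psi)+\kappa .$$

For $x,y\in\mathbb P^1$ put $x\wedge y=x_0y_1-x_1y_0$ and
$$\lambda_v(x,y)=-\log\frac{|x\wedge y|_v}{\|x\|_v\|y\|_v}+\kappa_v\log2\ \ge0 .$$
The triangle inequality reads
$$\lambda_v(x,z)\ge\min\{\lambda_v(x,y),\lambda_v(y,z)\}-\kappa_v\log 2. \tag{2.1}$$

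Let $\psi$ have degree $D$. An *error function* for $\psi$ is a function
$$c_v=C\Big(\kappa_v+\sum_{\gamma\in\Theta}\big|\log|\gamma|_v\big|\Big),$$
where $C\ge1$ and $|\Theta|$ are bounded in terms of $D$, and each $\gamma\in\Theta\subset\overline K^*$ has $h(\gamma)\ll_D H(\psi)$. Then $\sum_vc_v\ll_D H(\psi)$.

Let $\Psi=(F,G)$ be a homogeneous lift of $\psi$ with one coefficient equal to $1$. Take $\Theta$ to contain its nonzero coefficients and its resultant. For suitable $C$, the standard resultant estimates give
$$\log\|\Psi\|_v\le c_v,\qquad \big|\log\|\Psi(x)\|_v-D\log\|x\|_v\big|\le c_v, \tag{2.2}$$
$$\lambda_v(\psi(x),\psi(y))\ge\lambda_v(x,y)-c_v. \tag{2.3}$$
For (2.3) one uses that $x\wedge y$ divides $\Psi(x)\wedge\Psi(y)$. We also have the standard estimates (compare [HS, §2])
$$|h(\psi(x))-Dh(x)|\ll_D H(\psi),\qquad |\hat h_\varphi-h|\ll H(\varphi),\qquad H(\varphi^k)\ll_k H(\varphi).$$

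For $u\in\overline K^*$ put $\varphi_u(z)=\varphi(uz)/u$. Then
$$\hat h_{\varphi_u}(x/u)=\hat h_\varphi(x),\qquad H(\varphi_u)\le H(\varphi)+(d+1)h(u). \tag{2.4}$$

We use the usual **covering bound**: in a normed space of dimension at most $r$, a set of diameter at most $R$ can be partitioned into at most $(1+4R/\rho)^r$ sets of diameter at most $\rho$. Since $2h(u)=\sum_v|\log|u|_v|$, this applies to finite subsets of a group of rank at most $r$, with the distance $h(u/u')$.

The *size* of a nonzero integer polynomial is the maximum of its degree and the logarithm of the sum of the absolute values of its coefficients. The size of a product is at most the sum of the sizes of the factors.

### 2.2. Results quoted from the literature

**(A) Uniform Bogomolov for tori** [BZ]; see also [BG, §4.2]. For each $D$ there are $\eta_0>0$ and $N_0$ with the following property. An irreducible curve of degree at most $D$ in $\mathbb G_m^2$ over $\overline{\mathbb Q}$ that is not a translate of a subtorus has at most $N_0$ points with $h(x)+h(y)\le\eta_0$.

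**(B) The hypergeometric lemma** [BS]; see also [BG, §5.2]. Let $a,b,w,1-w\in\overline{\mathbb Q}^*$ and let $k\ge2$ be an integer. If $aw^{2k}+b(1-w)^{2k}=1$, then
$$h(w)\le c+\frac{h(a)+h(b)}{k-1},$$
where $c$ is an absolute constant.

**(C) Effective unit equations.** Let $w$ and $1-w$ be $S$-units of a field $L$.

- Suppose that $L$ is a number field, and that $B\ge2$ bounds $[L:\mathbb Q]$, $\log|\operatorname{disc}L|$ and $\sum_{\mathfrak p\in S}\log N\mathfrak p$. Then $h(w)\le\exp(B^{c})$, with $c$ absolute. This is a weak form of the bounds in [GY].
- Suppose that $L$ is a function field of genus $g$ over $\overline{\mathbb Q}$. Then $\deg w\le\max(0,2g-2+|S|)$ [M].

**(D) Small points on hypersurfaces over $\mathbb Q$** [AV]; see also [AD] and [AS]. For each $n$ there is $c=c(n)$ with the following property. Let $V\subset\mathbb G_m^n$ be a $\mathbb Q$-irreducible hypersurface of degree at most $\Delta$, where $\Delta\ge2$. Every point of $V$ whose coordinates have height at most $\Delta^{-c}$ lies in a torsion coset contained in $V$. Moreover $V$ contains at most $\Delta^c$ maximal torsion cosets. Here a torsion coset is a translate of a possibly trivial subtorus by a torsion point.

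**(E) Arithmetic Bézout** [BGS], [KPS]. For a $\mathbb Q$-irreducible variety $V\subset\mathbb A^q$, let $\sigma(V)$ be the sum of the degree and the Faltings height of its projective closure. Let $G$ be an integer polynomial of size at most $A$, where $A\geq1$, that does not vanish identically on $V$. Then every $\mathbb Q$-component $V'$ of $V\cap\{G=0\}$ satisfies $\sigma(V')\ll_q A\,\sigma(V)$. If $V$ is the Galois orbit of a point $P$, then $[\mathbb Q(P):\mathbb Q]+h(P)\ll_q\sigma(V)$.

### 2.3. Passing to a unit equation

From now on $\varphi$ is non-monomial of degree $d$. Let $Z=(\varphi^2)^{-1}\{0,\infty\}$.

As observed in [K+], $|Z|\ge3$. Otherwise $\varphi$ would be totally ramified over every point of $\{0,\infty\}\cup\varphi^{-1}\{0,\infty\}$. Riemann–Hurwitz allows only two such points, so $\varphi$ would be monomial.

Fix a Möbius map $w$ sending three points of $Z$ to $0,1,\infty$. The points of $Z$ and the map $w$ have height $O(H(\varphi))$. Represent the points of $Z$ by vectors $(\beta,1)$ or $(1,0)$. Each $g\in\{\varphi^2,w,1-w\}$ then has the form
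$$g(x)=\gamma_g\prod_{\beta\in Z}(x\wedge\beta)^{\operatorname{ord}_\beta g},\qquad \gamma_g\in K(Z)^*,\quad h(\gamma_g)\ll H(\varphi).$$

Enlarge the error function for $\varphi$ by adding to $\Theta$ the three $\gamma_g$, the nonzero finite points of $Z$, and the differences of distinct finite points of $Z$. For suitable $C$ we obtain
$$\lambda_v(\beta,\beta')\le c_v\qquad(\beta\ne\beta'\text{ in }Z), \tag{2.5}$$
$$\Big|\log|g(x)|_v+\sum_{\beta\in Z}(\operatorname{ord}_\beta g)\,\lambda_v(x,\beta)\Big|\le c_v\qquad(x\notin Z). \tag{2.6}$$

**Lemma 2.1.** *Let $\varphi\in K(z)$, $x\in\mathbb P^1(K)\setminus Z$ and $u_1,\dots,u_k\in K^*$, where $k\geq0$. Suppose that $\varphi^2(x)$ is a unit at every non-archimedean place at which all the $u_i$ are units. Let $B\ge2$ bound $H(\varphi)$ and $\sum h(u_i)$.*

*(a) If $K$ is a function field of genus at most $B$, then $\hat h_\varphi(x)\ll B$.*

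*(b) If $K$ is the number field generated by the ratios of the coefficients of $\varphi$, and $[K:\mathbb Q]\le B$, then $\hat h_\varphi(x)\le\exp(B^{O(1)})$.*

*Proof.* The extension $L=K(Z)$ is Galois of degree $O(1)$ over $K$. Let $S$ be the set of places of $L$ where $c_v\ne0$ or some $|u_i|_v\ne1$.

Let $v\notin S$. By (2.1) and (2.5), at most one $\lambda_v(x,\beta)$ is nonzero. By (2.6) for $\varphi^2$, all of them vanish. By (2.6) for $w$ and $1-w$, both $w(x)$ and $1-w(x)$ are therefore $S$-units. Also $\hat h_\varphi(x)=h(w(x))+O(B)$.

In case (a), $|S|\ll B$. Outside $S$ the finite points of $Z$ are integral with distinct residues, so $L/K$ is unramified there. Hence $L$ has genus $O(B)$.

In case (b), $\sum_{\mathfrak p\in S}\log N\mathfrak p\ll B^2$. The field $L$ is generated over $\mathbb Q$ by $O(1)$ numbers of degree and height $O(B)$, so $\log|\operatorname{disc}L|\le B^{O(1)}$.

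In both cases (C) gives the result. ∎

## 3. Small points

**Lemma 3.1.** *There are $\eta>0$ and $N_1$, depending only on $d$, such that if $H(\varphi)>0$ then fewer than $N_1$ points $y\in\mathbb P^1(\overline K)$ satisfy $h(y)+h(\varphi(y))\le\eta H(\varphi)$.*

*Proof.* Suppose that $y_1,\dots,y_{2d+1}$ are distinct such points. Consider the linear equations
$$(F'(y_i),G'(y_i))\wedge\varphi(y_i)=0$$
in the $2d+2$ coefficients of two forms $F',G'$ of degree $d$. Let $(F,G)$ be a lift of $\varphi$. For any solution, the form $F'G-FG'$ has $2d+1$ zeros and so vanishes. Hence the solutions are exactly the multiples of $(F,G)$. Cramer's rule gives
$$h(\varphi)\le\sum_i\big(d\,h(y_i)+h(\varphi(y_i))\big)+\kappa\log(2d+1)!.$$

If $\eta\le1/(2d(2d+1))$, this implies $H(\varphi)\le\kappa H_0$ for some $H_0=H_0(d)$. For function fields this is a contradiction.

For number fields, the graph of $\varphi$ in $\mathbb G_m^2$ is not a translate of a subtorus, because $\varphi$ is not monomial. Take $\eta\le\eta_0/H_0$ and apply (A), allowing for the at most $2d+2$ points where $y$ or $\varphi(y)$ is $0$ or $\infty$. ∎

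The next lemma is an elementary finite substitute for the symmetry of the Arakelov–Zhang pairing [PST].

**Lemma 3.2.** *Let $\psi$ have degree $D\ge2$ and let $\zeta$ be a root of unity. Let $x_1,\dots,x_N\in\mathbb P^1(\overline K)$ be distinct points of height at most $\rho$, and let $t$ be an integer with $1\le t\le N/D$. Then, counting preimages with multiplicity,*
$$\sum_{\psi(y)=\zeta}h(y)\le\max_ih(\psi(x_i))+\kappa\log2+O_D\Big(\frac{N\rho+\kappa\log N}{t}+\frac tNH(\psi)\Big).$$

*Proof.* Take $\Psi=(F,G)$ as in (2.2), and factor $F-\zeta G=\ell_1\cdots\ell_D$ into linear forms. Put
$$M_v=\prod_j\|\ell_j\|_v,\qquad e_v=\kappa_v\log N!-\sum_{i<i'}\log\frac{|x_i\wedge x_{i'}|_v}{\|x_i\|_v\|x_{i'}\|_v}.$$
Then $\sum_v\log M_v=\sum_{\psi(y)=\zeta}h(y)$. The lemmas of Gauss and Gelfond give $\log M_v\le O_D(c_v)$. The product formula gives $\sum_ve_v\le\kappa N\log N+N^2\rho$.

Fix $v$, and put $a_{ij}=|\ell_j(x_i)|_v/(\|\ell_j\|_v\|x_i\|_v)\le2^{\kappa_v}$. We claim that for each $j$ there is a set $I_j$ of $N-t$ indices such that
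$$t\sum_{i\in I_j}\log a_{ij}\ge-e_v .$$
To see this, rescale $\ell_j$ and interchange the variables if necessary, so that $\ell_j=X-\beta Y$ with $|\beta|_v\le1$. The forms
$$X^aY^{N-1-a}\quad(0\le a<t),\qquad \ell_j^tX^{a-t}Y^{N-1-a}\quad(t\le a<N)$$
arise from the monomials by a unitriangular change of basis. So their evaluation determinant at the $x_i$ is $\pm\prod_{i<i'}x_i\wedge x_{i'}$. In row $i$, the first $t$ entries have absolute value at most $\|x_i\|_v^{N-1}$, and the others at most $a_{ij}^t\|x_i\|_v^{N-1}$. Expanding the determinant proves the claim.

The set $I=\bigcap_jI_j$ omits at most $Dt$ indices, so
$$\sum_{i\in I}\log a_{ij}\ge-e_v/t-Dt\kappa_v\log2.$$
Define
$$g_{i,v}=\log\|\Psi(x_i)\|_v-D\log\|x_i\|_v-\log M_v+\kappa_v\log 2.$$
Since $|F(x)-\zeta G(x)|_v\le2^{\kappa_v}\|\Psi(x)\|_v$, we have $g_{i,v}\ge\sum_j\log a_{ij}$. By (2.2) we also have $g_{i,v}\ge-O_D(c_v)$. Using the first bound on $I$ and the second off $I$ gives
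$$\sum_{i=1}^Ng_{i,v}\ge-De_v/t-O_D(tc_v).$$
Sum over $v$, divide by $N$, and use $h(x_i)\geq0$. ∎

**Lemma 3.3.** *There are $\varepsilon_1>0$ and $N_2$, depending only on $d$, such that if $H=H(\varphi)>0$ then fewer than $N_2$ points $x$ satisfy both $h(x)\le\varepsilon_1H$ and $\hat h_\varphi(x)\le\varepsilon_1H$.*

*Proof.* Suppose there are $N$ such points $x_i$. Then $h(\varphi^j(x_i))\le d^j\varepsilon_1H+O(H)$ for every $j$.

Let $k\geq 1$, and choose a root of unity $\zeta$ that is not a critical value of $\varphi^{k+1}$. For $N$ large in terms of $k$, apply Lemma 3.2 with $t=\lfloor\sqrt N\rfloor$. For $j=k$ and $j=k+1$, the mean height of the points of $\varphi^{-j}(\zeta)$ is then at most
$$H\left(\varepsilon_1+O(d^{-k})+O_k\Big(\varepsilon_1\sqrt N+\frac{\log N}{\sqrt N}\Big)\right).$$
Choose first $k$ large, with $d^{k+1}\ge2N_1$, then $N=N_2$ large, and then $\varepsilon_1$ small, so that this is at most $\eta H/4$.

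The mean of $h(y)+h(\varphi(y))$ over the $d^{k+1}$ distinct points of $\varphi^{-k-1}(\zeta)$ is now at most $\eta H/2$. So at least half of these points satisfy the inequality in Lemma 3.1, a contradiction. ∎

Call $u\in\overline K^*$ **small** for $\varphi$ if $\hat h_\varphi(u)<\varepsilon H(\varphi_u)$, where $\varepsilon$ is fixed by the next proposition. By (2.4), $u$ is small for $\varphi$ if and only if $u/u_0$ is small for $\varphi_{u_0}$.

**Proposition 3.4.** *There are $\varepsilon>0$ and an integer $C_1$, depending only on $d$, such that a subgroup of $\overline K^*$ of rank at most $r$ contains at most $C_1^{r+1}$ small points.*

*Proof.* Let $U$ be a nonempty finite set of small points in the group. Conjugate by an element of $U$ that minimizes $H(\varphi_u)$. We may then assume that $1\in U$ and that $0<H:=H(\varphi)\le H(\varphi_u)$ for all $u\in U$.

By (2.4) there is $b=b(d)$ such that, for $u\in U$,
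$$H(\varphi_u)\le bH+(d+1)\hat h_\varphi(u)\le bH+(d+1)\varepsilon H(\varphi_u).$$
Take $\varepsilon\le\min\{1/(2d+2),\ \varepsilon_1/(2b)\}$. Then $H(\varphi_u)\le2bH$. It follows that $\hat h_\varphi(u)\le\varepsilon_1H$ and $h(u)\ll H$.

By the covering bound, $U$ splits into $O(1)^r$ parts of diameter at most $\varepsilon_1H$. If $u,u'$ lie in the same part, then $h(u'/u)$ and $\hat h_{\varphi_u}(u'/u)$ are both at most $\varepsilon_1H(\varphi_u)$. By Lemma 3.3 applied to $\varphi_u$, each part has fewer than $N_2$ elements. ∎

## 4. An exponential gap principle

In this section $K$ is a number field, $H=H(\varphi)\ge1$, and
$$\hat h_\varphi(1)\ge\varepsilon H. \tag{4.1}$$
Put $z_n=\varphi^n(1)$ and $T_n=\hat h_\varphi(z_n)=d^n\hat h_\varphi(1)$. When $z_n\ne0,\infty$, define the *profile* of $z_n$ to be the function
$$p_n(v)=\frac{\log|z_n|_v}{T_n}.$$
In the norm $\|p\|=\sum_v|p(v)|$ we have $\|p_n\|=2h(z_n)/T_n\ll1$.

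**Proposition 4.1.** *There is $\delta=\delta(d)>0$ with the following property. Let $l\geq0$, $m\ge l+2$ and $n\ge m+1/\delta$. Suppose that $p_l,p_m,p_n$ are defined and pairwise within distance $\delta$. Then $n>\delta d^{\,l}$.*

*Proof.* The implied constants below do not depend on $\delta$, which we take small. Suppose that $n\le\delta d^l$. By (4.1),
$$nH\ll\delta T_l. \tag{4.2}$$
For $j\in\{m,n\}$ put $x_j=z_{j-2}$, which is not in $Z$. We will show that $x_m$ and $x_n$ are close to the same point of $Z$ at most places, and then apply (B).

*Step 1: the nearest point of $Z$.* For each $v$, choose $\beta_j(v)\in Z$ maximizing $\lambda_v(x_j,\beta)$. By (2.1) and (2.5), every other $\beta\in Z$ has $\lambda_v(x_j,\beta)\le2c_v$. Put $e_\beta=|\operatorname{ord}_\beta\varphi^2|$, so that $1\le e_\beta\le d^2$. Then (2.6) gives, for all $\beta\in Z$,
$$\lambda_v(x_j,\beta)=\mathbf 1_{\beta=\beta_j(v)}\,\frac{T_j|p_j(v)|}{e_\beta}+O(c_v). \tag{4.3}$$

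Let $\mu(v)=\min\{|p_l(v)|,|p_m(v)|,|p_n(v)|\}$ if the three profiles have the same sign at $v$, and let $\mu(v)=0$ otherwise. At each $v$, the difference $|p_j(v)|-\mu(v)$ is nonnegative and is at most the sum of the three pairwise absolute differences of the profiles. Hence
$$\sum_v\big(|p_j(v)|-\mu(v)\big)\le3\delta. \tag{4.4}$$

*Step 2: the two nearest points usually agree.* At each $v$ there is $\xi\in\{0,\infty\}$ such that $\lambda_v(z_j,\xi)\ge T_l\mu(v)$ for $j=l,m,n$. Therefore
$$\lambda_v(z_l,z_m),\ \lambda_v(z_l,z_n)\ \ge\ T_l\mu(v)-c_v.$$
Apply $\varphi^{n-l-2}$ to the first pair and $\varphi^{m-l-2}$ to the second. The resulting pairs are
$$(x_n,\ z_{m+n-l-2})\qquad\text{and}\qquad(x_m,\ z_{m+n-l-2}).$$
They have the same second entry, so (2.3) and (2.1) give
$$\lambda_v(x_m,x_n)\ge T_l\mu(v)-nc_v. \tag{4.5}$$

Suppose that $\beta_m(v)\ne\beta_n(v)$. By (2.1) and (2.5), one of
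$$\lambda_v(\beta_m(v),x_m),\qquad\lambda_v(x_m,x_n),\qquad\lambda_v(x_n,\beta_n(v))$$
is at most $3c_v$. In each case (4.3) or (4.5) gives $T_l\mu(v)\ll nc_v$. By (4.2), the sum of $\mu(v)$ over all such places is $O(\delta)$. Combining this with (4.2)–(4.4), we obtain
$$\sum_v\left|\frac{\lambda_v(x_m,\beta)}{T_m}-\frac{\lambda_v(x_n,\beta)}{T_n}\right|\ll\delta\qquad(\beta\in Z). \tag{4.6}$$

*Step 3: the contradiction.* Put $w_j=w(x_j)\notin\{0,1,\infty\}$ and $M=d^{n-m}=T_n/T_m\ge1/\delta$. By (4.6), and by (2.6) for $w$ and $1-w$,
$$h\big(w_n/w_m^M\big)+h\big((1-w_n)/(1-w_m)^M\big)\ll\delta MT_m.$$
Also
$$h(w_m)=h(x_m)+O(H)=d^{-2}T_m+O(\delta T_m). \tag{4.7}$$

Let $k=\lfloor M/2\rfloor$, $a=w_n/w_m^{2k}$ and $b=(1-w_n)/(1-w_m)^{2k}$. Then $aw_m^{2k}+b(1-w_m)^{2k}=1$, and
$$h(a)+h(b)\ll\delta MT_m+T_m\ll\delta MT_m.$$
By (B) and (4.2), $h(w_m)\ll1+\delta T_m\ll\delta T_m$. For small $\delta$ this contradicts (4.7). ∎

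## 5. Eliminating the parameters

In this section implied constants depend only on $q$. The essential feature of the following bound is that it does not depend on the point $P$.

**Proposition 5.1.** *For each $q\ge1$ there is a positive integer $c(q)$ with the following property. Let $P\in\overline{\mathbb Q}^{\,q}$, let $\Gamma\subset\overline{\mathbb Q}^*$ have rank at most $r$, and let $A\ge2$ be an integer. Let $Y$ be the set of elements of $\Gamma$ of the form $G(P)/G'(P)$, where $G,G'$ are integer polynomials of size at most $A$ and $G'(P)\neq0$. Then*
$$|Y|\le A^{c(q)(r+1)}.$$

*Proof.* The set $Y$ is finite. Let $Y'=\{y/y':y,y'\in Y\}$. Its elements are represented in the same way by polynomials of size at most $2A$.

*Step 1. Every tuple $(y_0,\dots,y_q)$ of elements of $Y'$ is a zero of a nonzero integer polynomial $Q$ of size at most $\Delta=A^{O(1)}$.*

Write $y_j=G_j(P)/G_j'(P)$ and put $E=(2(q+1)A)^q$. Consider the $(E+1)^{q+1}$ polynomials
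$$\prod_{j=0}^qG_j^{e_j}(G_j')^{E-e_j}\qquad(0\le e_j\le E).$$
Each has size at most $2(q+1)AE$. They lie in a space of dimension at most $(2(q+1)AE+1)^q$, which is less than $(E+1)^{q+1}$. By Cramer's rule they satisfy a nontrivial linear relation with integer coefficients of absolute value at most $\exp(A^{O(1)})$. Evaluate this relation at $P$ and divide by $\prod_j G_j'(P)^E$.

*Step 2. There is $\Lambda=A^{O(1)}$, with $\Lambda\geq1$, such that every such tuple has an index $j$ with*
$$h(y_j)\le\Lambda\max\{1,h(y_0),\dots,h(y_{j-1})\}.$$

Take the least $j$ for which $Q(y_0,\dots,y_j,X_{j+1},\dots,X_q)$ vanishes identically. View $Q(y_0,\dots,y_{j-1},X_j,\dots,X_q)$ as a polynomial in $X_{j+1},\dots,X_q$. One of its coefficients is a nonzero polynomial in $X_j$, and this polynomial vanishes at $y_j$. Its height is at most $\Delta(1+\sum_{i<j}h(y_i))$. The height of a root exceeds the height of the polynomial by at most $\log 2$.

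*Step 3. For $0<\rho\le1$, the set $Y$ splits into at most $(1+8\Lambda)^{r(q+1)}(1+2/\rho)^r$ parts of diameter at most $\rho$.*

Put $t_0=1$. Let $t_{j+1}$ be the least height of an element of $Y'$ that exceeds $\Lambda t_j$, as long as there is one. By Step 2 this process stops at some $t_k$ with $k\le q$. So $Y$ has diameter at most $\Lambda t_k$.

By the covering bound, a subset of $Y$ of diameter at most $\Lambda t_j$ splits into at most $(1+8\Lambda)^r$ parts of diameter at most $t_j/2$. If $j\ge1$, no element of $Y'$ has height strictly between $\Lambda t_{j-1}$ and $t_j$, so these parts in fact have diameter at most $\Lambda t_{j-1}$. After $k+1$ rounds all parts have diameter at most $1/2$. One more application of the covering bound proves the claim.

*Step 4. For a suitable $\rho=A^{-O(1)}$, at most $A^{O(1)}$ elements of $Y'$ have height at most $\rho$.*

Let $c$ be the constant in (D) for $n=q+1$, and put $\rho=\Delta^{-c}$. Let $y=(y_0,\dots,y_q)$ be a tuple of elements of $Y'$ of height at most $\rho$. By Step 1 it is a zero of a $\mathbb Q$-irreducible polynomial $Q_1$ of degree at most $\Delta$. By (D), $y$ lies in a maximal torsion coset $\tau\mathbb T$ of $\{Q_1=0\}$.

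By linear independence of characters, two distinct monomials of $Q_1$ agree on $\mathbb T$. Their quotient is constant on $\tau\mathbb T$, with value a root of unity $\omega$. The Galois conjugates of $\tau\mathbb T$ are again maximal torsion cosets of $\{Q_1=0\}$. So $\omega$ has degree at most $\Delta^c$, and hence order at most $2\Delta^{2c}$. Thus $y$ satisfies a nontrivial relation $\prod y_j^{e_j}=1$ with $|e_j|\le\Lambda':=2\Delta^{2c+1}$. Call such a relation *short*.

Among the elements of $Y'$ of height at most $\rho$, choose a longest tuple $y_1,\dots,y_k$ with no short relation. Then $0\leq k\le q$. Every element $u\in Y'$ of height at most $\rho$ satisfies an equation
$$u^e=\prod_{j=1}^k y_j^{e_j},\qquad 1\le e\le\Lambda',\quad |e_j|\le\Lambda'.$$
There are at most $(\Lambda')^2(2\Lambda'+1)^q$ such $u$. This proves Step 4.

Finally, apply Step 3 with this $\rho$. There are at most $A^{O(r)}$ parts. Dividing a part by one of its elements and using Step 4 shows that each part has at most $A^{O(1)}$ elements. ∎

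## 6. Proofs of the theorems

### 6.1. Lacunary sequences of visits

Let $\varphi\in\overline{\mathbb Q}(z)$ satisfy (4.1), and let $\Gamma\subset\overline{\mathbb Q}^*$ have rank at most $r$. The points $z_n=\varphi^n(1)$ are distinct, since $\hat h_\varphi(1)>0$. Put
$$q=2d+1,\qquad R=3c(q)(r+1),\qquad J=C_1^R+1+R,\qquad N=qJ+r+1.$$
Note that $N\le O(1)^{r+1}$.

**Proposition 6.1.** *There is an integer $n_*=n_*(d)$ such that no sequence of integers $n_0,\dots,n_N$ satisfies*
$$n_0\ge n_*+r,\qquad n_{i+1}\ge\exp\exp n_i,\qquad z_{n_i}\in\Gamma\ \text{ for all } i. \tag{6.1}$$

*Proof.* Suppose that such a sequence exists. No implied constant below depends on $r$ or on $n_*$, which we choose last.

Normalize one nonzero coefficient of $\varphi$ to be $1$, and let $P\in\mathbb A^q(\overline{\mathbb Q})$ be the vector of the other coefficients. Replace those coefficients by variables and iterate the homogeneous lift, starting from $(1,1)$. The $n$th iterate is a pair $(U_n,W_n)$ of integer polynomials, which have size $O(d^n)$ by induction. Put $f_n=U_n/W_n$. For each $i$, both $U_{n_i}(P)$ and $W_{n_i}(P)$ are nonzero, and $f_{n_i}(P)=z_{n_i}$.

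We construct $\mathbb Q$-irreducible varieties $\mathbb A^q=V_0\supset V_1\supset\dots\supset V_q$ such that
$$P\in V_k,\qquad\dim V_k=q-k,\qquad\sigma(V_k)\le\exp(O(n_{kJ})). \tag{6.2}$$
There are only $q$ stages, so the implied constant may grow at each stage. Suppose that $V_k$ has been constructed, with $k<q$, and put $i=kJ$.

*Step 1. Among $f_{n_{i+1}},\dots,f_{n_{i+J}}$ there are $R$ functions that are multiplicatively independent on $V_k$.*

Cut $V_k$ by general hyperplanes through $P$ and take a component through $P$. This gives an irreducible curve $X\subset V_k$ over $\overline{\mathbb Q}$, with $P\in X$ and $\deg X\le\deg V_k$. Its function field has genus at most $(\deg X)^2$.

The coordinate functions on $X$ define a map $\psi$ over this function field, with $h(\psi)=\deg X>0$. Since $\psi$ specializes to $\varphi$ at $P$, it is non-monomial of degree $d$. The functions $u_j=f_{n_j}|_X=\psi^{n_j}(1)$ are nonzero and distinct, because their values at $P$ are. Also $h(u_j)\ll d^{n_j}\deg X$.

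If the $u_j$ with $i<j\le i+C_1^R+1$ generate a group of rank at least $R$ modulo constants, we are done. Otherwise, by the function field case of Proposition 3.4, one of them is not small:
$$\hat h_\psi(u_j)\ge\varepsilon\, h(\psi_{u_j}).$$

The integer $h(\psi_{u_j})$ is positive. For if it were zero, $\psi_{u_j}$ would have constant coefficients. Its $n_j$th iterate sends $1/u_j$ to $1$, so $u_j$ would be constant. Then $\psi$ would have constant coefficients, which it does not. Hence $\hat h_\psi(u_j)\ge\varepsilon$.

We claim that $u_{j+1},\dots,u_{j+R}$ are multiplicatively independent. If not, some $u_l$ in this list has a nonzero power in the group generated by $u_{j+1},\dots,u_{l-1}$. Apply Lemma 2.1(a) with $x=\psi^{n_l-2}(1)$ and $B=\exp(O(n_{l-1}))$. It gives
$$\varepsilon d^{\,n_l-n_j-2}\le\hat h_\psi(x)\le\exp(O(n_{l-1})).$$
So $n_l\ll n_{l-1}$, which contradicts (6.1) when $n_*$ is large. Independence on $X$ implies independence on $V_k$, so Step 1 is proved.

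*Step 2. Construction of $V_{k+1}$.*

Let $g_1,\dots,g_R$ be the functions from Step 1, and put $A=d^{\,n_{i+J}}$. For $a\in\{0,\dots,A\}^R$, the monomial $g^a=\prod_\nu g_\nu^{a_\nu}$ is a quotient of integer polynomials of size $O(RA^2)$ that do not vanish at $P$. Since $R\ll r+1$ and $A\ge2^{n_*+r}$, this size is at most $A^3$ when $n_*$ is large.

All the values $g^a(P)$ lie in $\Gamma$. By Proposition 5.1 there are at most $A^{3c(q)(r+1)}=A^R$ distinct values. There are $(A+1)^R$ exponent vectors, so $g^a(P)=g^{a'}(P)$ for some $a\ne a'$.

Clearing denominators gives an integer polynomial $G$ of size $O(A^3)$ with $G(P)=0$. By Step 1, $G$ does not vanish identically on $V_k$. Let $V_{k+1}$ be a $\mathbb Q$-component of $V_k\cap\{G=0\}$ containing $P$. By (E) it satisfies (6.2).

*Step 3. The contradiction.*

The variety $V_q$ is the Galois orbit of $P$. So $[\mathbb Q(P):\mathbb Q]$ and $H(\varphi)$ are at most $\exp(O(n_{qJ}))$.

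The $r+1$ numbers $z_{n_l}$ with $qJ<l\le N$ lie in $\Gamma$. Hence one of them, say $z_{n_l}$, has a nonzero power in the group generated by its predecessors in this list. The heights of those predecessors sum to $O(d^{n_{l-1}}H(\varphi))$. Apply Lemma 2.1(b) with $x=z_{n_l-2}$ and $B=\exp(O(n_{l-1}))$. Together with (4.1) it gives
$$\varepsilon d^{\,n_l-2}\le\hat h_\varphi(x)\le\exp\exp(O(n_{l-1})).$$
So $n_l\le\exp(O(n_{l-1}))$. This contradicts (6.1) when $n_*$ is large. ∎

### 6.2. Reduction to algebraic numbers

Suppose that $\Gamma$ contains $M>r$ distinct points $u_1,\dots,u_M$ that either lie in one orbit, listed in order, or are all preperiodic. Consider the following conditions on the coefficients of $\varphi$ and on the $u_i$:

- $\varphi$ has degree $d$ and is not monomial;
- the $u_i$ are distinct and nonzero;
- the $u_i$ satisfy a given set of $M-r$ independent multiplicative relations;
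- the $u_i$ satisfy given equations $\varphi^{m_i}(u_1)=u_i$, or given preperiodicity equations.

We choose the relations and equations to be ones that the original data satisfy. These conditions define a constructible set over $\mathbb Q$ with a $K$-point. By the Nullstellensatz it has a $\overline{\mathbb Q}$-point, whose coordinates $u_i$ generate a group of rank at most $r$. It therefore suffices to prove both theorems over $\overline{\mathbb Q}$.

### 6.3. Proof of Theorem 3

Over $\overline{\mathbb Q}$ we have $H(\varphi_u)\ge1$ for all $u$. So every preperiodic point in $\Gamma$ is small, and Proposition 3.4 applies. ∎

### 6.4. Proof of Theorem 1

By Proposition 3.4, at most $C_1^{r+1}$ points of $\mathcal O_\varphi(\alpha)\cap\Gamma$ are small. If all of them are small, we are done. Otherwise let $u$ be the first point of the orbit that lies in $\Gamma$ and is not small. Replace $\varphi$ by $\varphi_u$. Since $u^{-1}\Gamma=\Gamma$, it remains to bound
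$$\mathcal N=\{n\ge0:\varphi^n(1)\in\Gamma\}$$
under the assumption (4.1).

The profiles $p_n$ for $n\in\mathcal N$ have norm $O(1)$ and span a real vector space of dimension at most $r$. By the covering bound, $\mathcal N$ splits into $O(1)^r$ classes, in each of which the profiles are pairwise within distance $\delta$.

Let $m_1<m_2<\cdots$ be the elements of one class, and put $b=\lceil1/\delta\rceil+2$. Proposition 4.1, applied to $m_i,m_{i+2},m_{i+b}$, gives
$$m_{i+b}>\delta d^{\,m_i}$$
whenever $m_{i+b}$ exists. Apply this three times, enlarging $n_*$ if necessary. We obtain $m_{i+3b}\ge\exp\exp m_i$ whenever $m_i\ge n_*$ and $m_{i+3b}$ exists.

If the class had more than $n_*+r+3bN$ elements, the sequence
$$n_j=m_{\,n_*+r+1+3bj}\qquad(0\le j\le N)$$
would satisfy (6.1), contrary to Proposition 6.1. Hence
$$|\mathcal O_\varphi(\alpha)\cap\Gamma|\le C_1^{r+1}+O(1)^r\,(n_*+r+3bN)\le C(d)^{r+1}.\qquad∎$$
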